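\documentclass{article}
\usepackage{amsmath,amsthm,amsfonts,amssymb}
\usepackage[utf8]{inputenc}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\newcommand{\eps}{\varepsilon}
\newcommand{\R}{\mathbb{R}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\pa}{\partial}
\newcommand{\DD}{\mathsf{D}}
\newcommand{\X}{\mathcal{X}}
\newcommand{\Z}{\mathcal{Z}}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prp}[thm]{Proposition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}

\title{Generic blow-up for reaction-diffusion equations of reversible chemistry}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We show that singularities can be the generic behaviour of a closed system of reversible chemical reactions with diffusion. For every dimension $N$ and reaction order $Q\ge3$ with $(N,Q)\ne(1,3)$, we construct a mass-conserving, detailed balanced mass action system for which the initial data admitting a global classical solution are nowhere dense in $L^p$, for all $1<p<N(Q-1)/2$. This covers trimolecular reactions and $L^2$ data in dimension three. The restrictions on $(N,Q)$ are optimal. The proof rests on a blow-up mechanism which is stable under perturbations of the data and of the coefficients.
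\end{abstract}

\section{Introduction}

This paper deals with systems of the form
\begin{equation}\label{sys}
\pa_t a_i-d_i\,\Delta a_i=f_i(a):=\sum_r(\beta^r_i-\alpha^r_i)\bigl(l_r\,a^{\alpha^r}-k_r\,a^{\beta^r}\bigr),\qquad i=1..n,
\end{equation}
in a smooth bounded domain $\Omega\subset\R^N$, with the no-flux condition
\begin{equation}\label{neu}
\nabla a_i\cdot\mathbf n=0\quad\text{on }\pa\Omega .
\end{equation}
Here $a_i\ge0$ are concentrations, $d_i,l_r,k_r$ are positive constants, $a^\alpha=\prod_j a_j^{\alpha_j}$, and the sum runs over finitely many reversible reactions
\[
\alpha^r_1\mathcal A_1+\dots+\alpha^r_n\mathcal A_n\rightleftharpoons\beta^r_1\mathcal A_1+\dots+\beta^r_n\mathcal A_n,\qquad \alpha^r,\beta^r\in\N^n .
\]
The \emph{order} $Q$ is the largest number of molecules on one side of a reaction. The system is \emph{detailed balanced} if some $a_\infty\in\,]0,\infty[^n$ satisfies $l_ra_\infty^{\alpha^r}=k_ra_\infty^{\beta^r}$ for all $r$. In that case
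\begin{equation}\label{ent}
\sum_i f_i(a)\log(a_i/a_{i\infty})\le0 ,
\end{equation}
and the free energy decreases. The system is \emph{mass-conserving} if $\sum_if_i=0$.

We write $L^p_+$ for the nonnegative elements of $L^p(\Omega)^n$. A \emph{classical solution on $]0,T[$} with datum $a_0\in L^p_+$ is a nonnegative solution in $C^{1,2}(]0,T[\times\overline\Omega)$ which tends to $a_0$ in $L^p$ as $t\to0$. A bounded datum has a unique maximal solution which is locally bounded in time. If its lifespan is finite, its $L^\infty$ norm blows up.
\bigskip

Whether such systems have global classical solutions is a long-standing question. Ca\~nizo, Desvillettes and Fellner \cite{CDF} used an improved duality estimate to treat quadratic reactions in dimension two, and a reaction of any order when the $d_i$ are close enough. It is now known that bounded data give global classical solutions of mass-conserving systems when $Q\le2$, in any dimension \cite{CGV,Sou,FMT}, and when $(N,Q)=(1,3)$ \cite{GV,YKSTZ}. Under \eqref{ent} alone, Fischer constructed global renormalised solutions \cite{Fi15} and proved weak-strong uniqueness \cite{Fi17}. Pierre and Schmitt \cite{PS97,PS23} showed by explicit examples that control of the mass does not prevent blow-up. Their nonlinearities do not come from reversible chemistry, and for that class the question is described as open in \cite{AKT}.

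A single singular solution would leave open the possibility that the model is regular except for specially prepared data. Our main result says that the regular data may be the exceptional ones. Throughout, we assume and denote
\begin{equation}\label{range}
Q\in\N,\quad Q\ge3,\quad (N,Q)\neq(1,3),\qquad \lambda:=\frac1{Q-1},\qquad p_c:=\frac{N(Q-1)}2>1 .
\end{equation}

\begin{prp}\label{main}
Assume \eqref{range}. There exists a mass-conserving, detailed balanced system \eqref{sys} of order $Q$ with the following property. For every smooth bounded domain $\Omega\subset\R^N$, every $p\in\,]1,p_c[$ and every $T>0$, there is an open and dense subset $\mathcal G_T$ of $L^p_+$ such that no datum in $\mathcal G_T$ has a classical solution of \eqref{sys}, \eqref{neu} on $]0,T[$.

In particular, every bounded datum in $\mathcal G_T$ leads to blow-up before time $T$, and the data in the dense $G_\delta$ set $\bigcap_k\mathcal G_{1/k}$ have no classical solution on any interval $]0,T[$.
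\end{prp}

This is a consequence of the existence of a stable singularity, which can be inserted into any datum at a small cost in $L^p$.

\begin{prp}\label{stable}
Consider the same system, and let $\Omega,p,T$ be as above. There is a set of positive continuous data, open in $C(\overline\Omega)^n$ and dense in $L^p_+$, for which the solution blows up at a time $T_*<T$ and at exactly one point $x_*\in\Omega$. For $t<T_*$ and $(t,x)$ near $(T_*,x_*)$,
\begin{equation}\label{rate}
C^{-1}\bigl(T_*-t+|x-x_*|^2\bigr)^{-\lambda}\le\sum_i a_i(t,x)\le C\bigl(T_*-t+|x-x_*|^2\bigr)^{-\lambda}.
\end{equation}
\end{prp}

\begin{rem}
The regularity results quoted above cover all pairs $(N,Q)$ excluded by \eqref{range}. The exponent $p_c$ is optimal too: for $p\ge p_c$, Weissler's contraction argument (\cite{We}, \cite[Section 15]{QS}) gives a local classical solution for every datum. Finally, the solutions in \eqref{rate} belong to $L^q(]0,T_*[\times\Omega)$ exactly when $q<(1+N/2)(Q-1)$. This is the exponent above which the bootstrap of \cite{CDF} yields boundedness.
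\end{rem}

\begin{rem}
The proofs still apply if the diffusion coefficients and rate constants are slightly changed, and if arbitrary reactions of order less than $Q$ are added, as long as detailed balance is kept. One can for instance add reactions $\mathcal A_i\rightleftharpoons\mathcal A_j$ for all $i,j$, which removes all nonzero boundary equilibria. Renormalised solutions then converge exponentially to equilibrium in $L^1$ \cite{FT}, although generic data produce singularities.
\end{rem}

\begin{rem}
The network is designed for the purpose. Its size depends on $N$ and $Q$, and its diffusion coefficients are far apart. We make no claim about systems consisting of a single reaction.
\end{rem}

The mechanism is as follows. A slowly diffusing autocatalyst blows up almost like the solution of an ordinary differential equation. A diffusing inhibitor, acting weakly, fixes the shape of the peak. The necessary mass is supplied by a cycle in which a fast species is turned into a slow one near the peak and released farther away.

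Blow-up driven by a non-diffusing component appears in \cite{MKSZ}. Stability of blow-up, for equations without conservation of mass, goes back to \cite{Br,MZ}; see \cite{GNZ} for systems. Realising prescribed rates through short-lived intermediates is a classical device of chemical kinetics, see e.g.\ \cite{Wi}. To pass from uniform to $L^p$ perturbations, we combine Fischer's truncated relative entropy \cite{Fi17} with an excess decay argument of the kind used in partial regularity theory \cite{GG}.
\medskip

Section \ref{s2} introduces a reduced system and an approximate self-similar solution, whose stability is proved in Section \ref{s3}. In Section \ref{s4} we build the reversible network and prove that it blows up. Section \ref{s5} treats $L^p$ perturbations and contains the Proofs of Propositions \ref{main} and \ref{stable}.

\section{A reduced system and its self-similar profile}\label{s2}

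All derivatives $\nabla^k$ are taken in $x$, and $A\asymp B$ means $C^{-1}B\le A\le CB$. For $d\ge0$ we set, on $\R^N$,
\[
G_dg(t)=\int_{-\infty}^te^{d(t-s)\Delta}g(s)\,ds .
\]

\subsection{Two lemmas on the heat equation}

\begin{lem}\label{barrier}
Let $\sigma>0$, $\Lambda\ge0$, $0<d\le D$, $s_0<t<T$, $\xi\in\R^N$, and $W(s,x)=T-s+|x-\xi|^2$. Let $v$ be a bounded smooth solution on $[s_0,t]\times\R^N$ of
\[
\pa_sv-d\Delta v+b\cdot\nabla v+\Pi v=g,
\]
where $|b|\le W^{-1/2}$, $\Pi\ge\Lambda/W$, $|g|\le(1+\Lambda)W^{-1-\sigma}$, and $|v|\le W^{-\sigma}$ at $s=s_0$. Then $|v|\le CW^{-\sigma}$, with $C=C(\sigma,D)$.

Moreover, if $|g|\le W^{-1-\sigma}$ for all $s\le t$, then $|G_dg|\le CW^{-\sigma}$ for $0\le d\le D$.
\end{lem}

\begin{proof}[Proof of Lemma \ref{barrier}]
Let $K=4D(\sigma+1)+3$ and $W_K=K(T-s)+|x-\xi|^2\asymp W$. Applying the operator to $W_K^{-\sigma}$ gives at least
\[
\sigma\bigl(K-4D(\sigma+1)-2\bigr)W_K^{-1-\sigma}+\Lambda W^{-1}W_K^{-\sigma}\ge c\,(1+\Lambda)W^{-1-\sigma}.
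\]
The maximum principle gives the first claim. For the second one, it is enough to take $g=W^{-1-\sigma}$ and to let $s_0\to-\infty$. The case $d=0$ is a direct integration.
\end{proof}

\begin{lem}\label{explicit}
Let $E$ be a positive definite symmetric matrix, and $P=-t+x\cdot Ex$ for $t<0$. Then $q_E:=P^\lambda\,G_1(\lambda P^{-1-\lambda})$ is given by
\begin{equation}\label{qE}
q_E=\int_0^\infty\frac{e^{-r}}{\sqrt{\det(I+4rE)}}\left(\frac{-t+x\cdot Ex}{-t+x\cdot E(I+4rE)^{-1}x}\right)^{\lambda}dr .
\end{equation}
In particular, $\nabla^2q_E(t,0)=8\lambda|t|^{-1}E^2\,\Phi(E)$, where
\[
\Phi(E)=\int_0^\infty\frac{re^{-r}}{\sqrt{\det(I+4rE)}}\,(I+4rE)^{-1}dr .
\]
There are $c_1,c_2>0$ such that $\Phi(I)=c_1I$ and, for symmetric $M$,
\begin{equation}\label{dPhi}
\Phi'(I)M=-c_2\bigl((\operatorname{tr}M)\,I+2M\bigr).
\end{equation}
\end{lem}

\begin{proof}[Proof of Lemma \ref{explicit}]
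We write $\lambda P^{-1-\lambda}=\Gamma(\lambda)^{-1}\int_0^\infty\sigma^\lambda e^{-\sigma P}d\sigma$ and use
\[
e^{s\Delta}e^{-\sigma x\cdot Ex}=\det(I+4\sigma sE)^{-1/2}\,e^{-\sigma x\cdot E(I+4\sigma sE)^{-1}x}.
\]
The substitution $r=\sigma s$, followed by integration in $\sigma$, gives \eqref{qE}. The Hessian is obtained from $E-E(I+4rE)^{-1}=4rE^2(I+4rE)^{-1}$. Differentiating under the integral gives \eqref{dPhi} with $c_2=2\int_0^\infty r^2e^{-r}(1+4r)^{-2-N/2}dr$.
\end{proof}

By \eqref{qE}, $q_I$ is a strictly increasing function of $y=|x|/\sqrt{-t}$, lying between two positive constants.

\subsection{The reduced system}

Let $m\ge4$, $\theta,\delta>0$ and $\kappa_k=(m-k)(m-k+1)/2$. We consider species $\X_0,\dots,\X_m$, with concentrations $u_0,\dots,u_m$, and $m+1$ \emph{transfers} with prescribed rates:
\begin{equation}\label{transfers}
\begin{aligned}
\X_0&\to\X_1, & S_0(u)&=\lambda\kappa_1\theta\,u_2^{Q-1}u_3,\\
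2\X_k&\to\X_{k-1}+\X_{k+1},\quad & S_k(u)&=\lambda\kappa_k\,u_2^Q\qquad(1\le k\le m-1),\\
\X_2&\to\X_m, & S_m(u)&=\lambda\delta\,u_2^{Q-1}u_3 .
\end{aligned}
\end{equation}
These rates do not follow the mass action law; this is corrected in Section \ref{s4}. The diffusion coefficients are
\begin{equation}\label{diff}
d_0=d_2=\eps:=\frac{\lambda c_1}{1+\lambda}\,\delta,\qquad d_1=D\ge1,\qquad d_3=\dots=d_m=1 .
\end{equation}
Put $w=u_2^{-1/\lambda}$ and $q=u_3/u_2$, so that $u_2^Q=w^{-1-\lambda}$. The second differences of $(\kappa_k)$ equal $1$, $\kappa_m=\kappa_{m+1}=0$, and $2\kappa_1-\kappa_2=\kappa_1(1+2/m)$. Hence the net production of $\X_j$ is $\lambda w^{-1-\lambda}\phi_j(q)$, where
\begin{equation}\label{phi}
\begin{gathered}
\phi_0=\kappa_1(1-\theta q),\qquad\phi_1=-\kappa_1\Bigl(1+\frac2m-\theta q\Bigr),\qquad\phi_2=1-\delta q,\\
\phi_3=\dots=\phi_{m-1}=1,\qquad\phi_m=1+\delta q .
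\end{gathered}
\end{equation}
For $\delta=0$, the resulting reaction-diffusion system has the following self-similar solution on $t<0$, where $W=-t+|x|^2$:
\begin{gather*}
U_0=G_0\bigl(\lambda W^{-1-\lambda}\phi_0(q_I)\bigr),\qquad U_1=G_D\bigl(\lambda W^{-1-\lambda}\phi_1(q_I)\bigr),\\
U_2=W^{-\lambda},\qquad U_3=\dots=U_m=G_1(\lambda W^{-1-\lambda})=W^{-\lambda}q_I .
\end{gather*}
Lemma \ref{barrier}, applied first to $U_3$, and the equations give
\begin{equation}\label{Ubounds}
|\nabla^kU_j|\le C_kW^{-\lambda-k/2},\qquad|\pa_tU_j|\le CW^{-1-\lambda}.
\end{equation}
The sources of $U_0$ and $U_1$ are almost opposite. Nevertheless both functions can be made positive. This is where we use $2\lambda<\min\{N,2\}$, which follows from \eqref{range}.

\begin{lem}\label{pump}
One can choose $\theta,m,D$ so that $U_j\asymp W^{-\lambda}$ for $j=0..m$.
\end{lem}

\begin{proof}[Proof of Lemma \ref{pump}]
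Only the lower bounds for $U_0$ and $U_1$ are in question. Let $N_*=\min\{N,2\}$ and $h_\theta(y)=(1+y^2)^{-1-\lambda}(1-\theta q_I(y))$. Define $\theta_0>0$ by $\int_0^\infty h_{\theta_0}y^{2\lambda-1}dy=0$. Since $q_I$ increases, $h_{\theta_0}$ changes sign once, from positive to negative, at some $y_0$. As $N_*>2\lambda$,
\[
\int_0^\infty h_{\theta_0}\,y^{N_*-1}dy=\int_0^\infty h_{\theta_0}\,y^{2\lambda-1}\bigl(y^{N_*-2\lambda}-y_0^{N_*-2\lambda}\bigr)dy<0 .
\]
We fix $\theta$ slightly below $\theta_0$, and then $m$ large, so that $h:=h_\theta+\frac2m(1+y^2)^{-1-\lambda}$ satisfies
\begin{equation}\label{signs}
\int_0^\infty h_\theta\,y^{2\lambda-1}dy>0,\qquad\int_0^\infty h\,y^{N_*-1}dy<0 .
\end{equation}
Both $h_\theta$ and $h$ change sign once, from positive to negative. The formula
\[
U_0=2\lambda\kappa_1|x|^{-2\lambda}\int_0^yh_\theta(r)\,r^{2\lambda-1}dr
\]
then shows that $U_0\ge cW^{-\lambda}$.

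Next, $U_1=\lambda\kappa_1|t|^{-\lambda}A(y)$, where $A$ tends to $0$ at infinity and
\begin{equation}\label{Aode}
\lambda A-D\,\psi^{-1}(\psi A')'=-h,\qquad\psi(y)=y^{N-1}e^{-y^2/4D},\qquad A'(0)=0 .
\end{equation}
Writing out the heat kernel, we find that $A(0)$ is a positive multiple of
\[
-\int_0^\infty h(y)\,K\Bigl(\frac y{\sqrt D}\Bigr)y^{N-1}dy,\qquad K(r)=\int_0^1(1-s)^{\lambda-1}s^{-N/2}e^{-r^2/4s}ds .
\]
As $r\to0$, $K(r)$ is equivalent to a positive multiple of $1$, $\log(1/r)$ or $r^{2-N}$, for $N=1$, $N=2$ or $N\ge3$ respectively. Let $y_1$ be the zero of $h$. By \eqref{signs}, there is $R>y_1$ such that
\[
\lim_{D\to\infty}\int_0^Rh(y)\,\frac{K(y/\sqrt D)}{K(1/\sqrt D)}\,y^{N-1}dy=\int_0^Rh\,y^{N_*-1}dy<0 .
\]
Since $h<0$ beyond $R$, we can fix $D\ge1$ with $A(0)>0$.

On $[0,y_1]$ we have $h\ge0$, so \eqref{Aode} shows that $A$ increases there. On $]y_1,\infty[$ we have $h<0$, so $A$ has no nonpositive local minimum. Thus $A>0$ everywhere. Finally, for $y\ge y_1+1$ we have $-h\ge cy^{-2-2\lambda}$, while the operator in \eqref{Aode} maps $y^{-2\lambda}$ to $O(y^{-2-2\lambda})$. The maximum principle gives $A\ge c'y^{-2\lambda}$ there, for some small $c'>0$.
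\end{proof}

From now on $\theta,m,D$ are fixed, and constants may depend on them.

\section{Stability of the profile}\label{s3}

The following \emph{a priori} estimate is the core of the paper. It imposes no orthogonality condition on the perturbation: the time and place of the singularity are free to move.

\begin{lem}\label{core}
There are $C,\delta_0>0$ such that the following holds for $\delta\le\delta_0$ and any $\tau_0>0$. Let $W_0=\tau_0-t+|x|^2$. Let $u$ be smooth on $[0,t_1]\times\R^N$, bounded together with its space derivatives, with $u_2>0$. Put $w=u_2^{-1/\lambda}$, $q=u_3/u_2$, and assume that for $j=0..m$ and $k\le4$,
\begin{gather}
\pa_tu_j-d_j\Delta u_j=\lambda w^{-1-\lambda}\phi_j(q)+e_j,\qquad|\nabla^ke_j|\le\delta^2w^{-1-\lambda-k/2},\label{red}\\
\bigl|\nabla^k\bigl(u_j(0,\cdot)-U_j(-\tau_0,\cdot)\bigr)\bigr|\le\delta^2\,W_0(0,\cdot)^{-\lambda-k/2},\label{init}\\
\mathcal N:=|\pa_tw+1|+|\nabla^2w-2I|+w^{1/2}|\nabla^3w|+w|\nabla^4w|\le\tfrac12 .\label{boot}
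\end{gather}
Then $\mathcal N\le C\delta$. Moreover, if $\tau(t)$ is the minimum of $w(t,\cdot)$ and $\xi(t)$ the point where it is attained, then
\begin{equation}\label{concl}
\bigl|u_j(t,x)-U_j(-\tau(t),x-\xi(t))\bigr|\le C\delta\,w^{-\lambda},\qquad\frac{|t+\tau(t)-\tau_0|}{\tau_0}+\frac{|\xi(t)|}{\sqrt{\tau_0}}\le C\delta .
\end{equation}
\end{lem}

\begin{proof}[Proof of Lemma \ref{core}]
Constants are independent of $\delta,\tau_0,t_1$. By \eqref{boot}, $w(t,\cdot)$ is uniformly convex, so $\tau>0$ and $\xi$ are well defined and smooth, and $|\nabla w|^2\le Cw$. By \eqref{init},
\begin{equation}\label{w0}
|\nabla^k(w-W_0)|\le C\delta^2W_0^{1-k/2}\quad\text{at time }0,\qquad k\le4 .
\end{equation}
We extend $w$ by $W_0$ to negative times. For a fixed $t\in[0,t_1]$ we write $\tau=\tau(t)$, $\xi=\xi(t)$ and
\[
W(s,x)=\tau+t-s+|x-\xi|^2 .
\]
Then \eqref{boot} and \eqref{w0} give $w\asymp W$ for all $s\le t$. Lemma \ref{barrier} will be used with this weight.
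\smallskip

Step 1: Derivative bounds. Since $\phi_3=1$ and $|\nabla^kw^{-1-\lambda}|\le Cw^{-1-\lambda-k/2}$, Lemma \ref{barrier} gives $|\nabla^ku_3|\le Cw^{-\lambda-k/2}$. Hence $|\nabla^kq|\le Cw^{-k/2}$ for $k\le4$. The equation for $u_2$ reads
\begin{equation}\label{weq}
\pa_tw-\eps\Delta w+\eps(1+\lambda)\frac{|\nabla w|^2}w=-1+\delta q+\tilde e,\qquad|\nabla^k\tilde e|\le C\delta^2w^{-k/2}\quad(k\le4).
\end{equation}
As $\eps\le C\delta$, it follows that
\begin{equation}\label{wt}
|\nabla^k(\pa_tw+1)|\le C\delta\,w^{-k/2},\qquad k\le2 .
\end{equation}
Let $v$ be a derivative of $w$ of order $k\in\{3,4\}$. Differentiating \eqref{weq}, we get
\[
\pa_tv-\eps\Delta v+2\eps(1+\lambda)\frac{\nabla w}w\cdot\nabla v=O(\delta\,w^{-k/2}).
\]
Lemma \ref{barrier} with $\sigma=k/2-1$, together with \eqref{w0}, yields
\begin{equation}\label{w34}
|\nabla^kw|\le C\delta\,w^{1-k/2},\qquad k=3,4 .
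\end{equation}

Step 2: The Hessian of $q$ at the peak. Let $E=E(t)=\frac12\nabla^2w(t,\xi)$ and
\[
P(s,x)=\tau+t-s+(x-\xi)\cdot E(x-\xi)\asymp W .
\]
The function $w-P$ vanishes at $(t,\xi)$ together with its first two space derivatives. We integrate \eqref{w34} from $\xi$ to $x$ at time $t$, and then \eqref{wt} backwards in time. The jump at $s=0$ is controlled by \eqref{w0}. We obtain, for $s\le t$ and $k\le2$,
\[
|\nabla^k(w-P)|\le C\delta\Bigl(1+\log\frac W\tau\Bigr)W^{1-k/2}\le C\delta\,\tau^{-\lambda/2}\,W^{1+\lambda/2-k/2}.
\]
Therefore $|\nabla^k(w^{-1-\lambda}-P^{-1-\lambda})|\le C\delta\tau^{-\lambda/2}W^{-1-\lambda/2-k/2}$. The function $u_3-G_1(\lambda w^{-1-\lambda})$ solves the heat equation with source $e_3$ and datum $u_3(0,\cdot)-U_3(-\tau_0,\cdot)$. Both parts of Lemma \ref{barrier} now give
\[
\bigl|\nabla^k\bigl(u_3-G_1(\lambda P^{-1-\lambda})\bigr)(t,\xi)\bigr|\le C\delta\,\tau^{-\lambda-k/2},\qquad k\le2 .
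\]
Since $q=w^\lambda u_3$, Lemma \ref{explicit} implies
\begin{equation}\label{hessq}
\tau\,\nabla^2q(t,\xi)=8\lambda E^2\Phi(E)+O(\delta).
\end{equation}

Step 3: The equation for $E$. Differentiating $\nabla w(t,\xi(t))=0$ and using \eqref{wt}, we find
\begin{equation}\label{xi}
|\dot\xi|\le C\delta\,\tau^{-1/2},\qquad\dot\tau=-1+O(\delta).
\end{equation}
We take the Hessian of \eqref{weq} at $(t,\xi)$, where $\nabla^2(|\nabla w|^2/w)=8E^2/\tau$. By \eqref{w34} and \eqref{xi}, the terms $\eps\Delta\nabla^2w$ and $\dot\xi\cdot\nabla\nabla^2w$ are $O(\delta^2/\tau)$. With \eqref{hessq} and the choice of $\eps$ in \eqref{diff}, this leaves
\[
\tau\dot E=4\lambda\delta\,E^2\bigl(\Phi(E)-\Phi(I)\bigr)+O(\delta^2).
\]
By \eqref{dPhi}, the Euclidean norm of $M=E-I$ satisfies
\[
\frac\tau2\frac d{dt}|M|^2\le\delta\bigl(-c|M|^2+C|M|^3+C\delta|M|\bigr).
\]
The right-hand side is negative when $|M|=C'\delta$, for $C'$ large and then $\delta$ small. As $|M(0)|\le C\delta^2$, we conclude that $|E(t)-I|\le C'\delta$ on $[0,t_1]$.
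\smallskip

Step 4: The Hessian of $w$ everywhere. Given $(t,x)$, let $r=|x-\xi(t)|$ and $s=\max\{0,t-r^2\}$. By \eqref{wt}, $|\nabla^2w(t,x)-\nabla^2w(s,x)|\le C\delta$. If $s=0$, we use \eqref{w0}. Otherwise $\tau(s)\ge\tau(t)+r^2/2$, so that $|x-\xi(s)|^2\le Cw(s,x)\le C\tau(s)$, and \eqref{w34} gives $|\nabla^2w(s,x)-2E(s)|\le C\delta$. In both cases $|\nabla^2w(t,x)-2I|\le C\delta$. Hence $\mathcal N\le C\delta$.
\smallskip

Step 5: The other components. Fix $t$ again. We now know that $|w-W|\le C\delta W$ for $0\le s\le t$. In particular $|W-W_0|\le C\delta W_0$ at $s=0$. Taking $x=0$ and $|x|=\sqrt{\tau_0}$ gives the second estimate in \eqref{concl}.

Let $\hat U_j(s,x)=U_j(s-t-\tau,x-\xi)$. By that estimate, \eqref{Ubounds} and \eqref{init}, we have $|u_j-\hat U_j|\le C\delta W^{-\lambda}$ at $s=0$. Moreover,
\[
(\pa_s-d_j\Delta)\hat U_j=\lambda W^{-1-\lambda}\phi_j(\hat U_3/\hat U_2)+O(\delta W^{-1-\lambda}).
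\]
Lemma \ref{barrier} gives $|u_3-\hat U_3|\le C\delta W^{-\lambda}$, hence $|q-\hat U_3/\hat U_2|\le C\delta$. A second application gives $|u_j-\hat U_j|\le C\delta W^{-\lambda}$ for every $j$.
\end{proof}

\section{A reversible network with stable blow-up}\label{s4}

\subsection{The reactions}

We identify a combination of species with its vector of coefficients. We write the $k$-th transfer in \eqref{transfers} as $\mu^k\to\pi^k$, and its rate as $S_k(u)=s_k\,u_2\,u^{\eta^k}$. Thus $|\mu^k|=|\pi^k|\in\{1,2\}$ and $|\eta^k|=Q-1$. For $k=0..m$, we introduce an intermediate species $\Z_k$, with diffusion coefficient $\eps$, and two reactions
\begin{equation}\label{network}
\begin{aligned}
\X_2+\eta^k&\rightleftharpoons\Z_k+\eta^k,\\
\Z_k+\mu^k+(Q-1-|\mu^k|)\,\X_2&\rightleftharpoons\pi^k+(Q-|\mu^k|)\,\X_2 .
\end{aligned}
\end{equation}
Their forward rate constants are $s_k$ and $1/\nu$, with $\nu>0$ small. There are $n=2m+2$ species. Each side of each reaction contains $Q$ molecules, so mass is conserved.

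For $\gamma\in\,]0,1[$, we define the backward constants by imposing detailed balance at the state where $\X_j$ has concentration $\gamma^{-2j^2}$ and each $\Z_k$ has concentration $\gamma^{-9}$. The first backward constant is then $s_k\gamma$. If $\X_j$ is given the weight $j^2$, each transfer increases the total weight by at least $1$. Hence the second backward constant is at most $\gamma^{-1}\gamma^2/\nu=\gamma/\nu$. All backward constants therefore tend to $0$ with $\gamma$.

We write $a=(v,z)$ for the concentrations of the $\X_j$ and the $\Z_k$, and $f^0$ for the nonlinearity given by the forward reactions alone. The letter $\DD$ denotes the diagonal matrix of the diffusion coefficients, or its restriction to the $\X_j$. With $\Gamma^k=\pi^k-\mu^k+\X_2$, the system $\pa_ta-\DD\Delta a=f^0(a)$ reads
\begin{equation}\label{forward}
\begin{aligned}
\pa_tv-\DD\Delta v&=\sum_k\Bigl(\frac{\Pi_k(v)\,z_k}\nu\,\Gamma^k-S_k(v)\,\X_2\Bigr),\\
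\pa_tz_k-\eps\Delta z_k&=S_k(v)-\frac{\Pi_k(v)\,z_k}\nu ,
\end{aligned}
\end{equation}
where $\Pi_k$ is a monomial of degree $Q-1$. The fast terms cancel in the variable
\begin{equation}\label{udef}
u=v+\sum_kz_k\,\Gamma^k,
\end{equation}
which satisfies
\begin{equation}\label{ueq}
\pa_tu-\DD\Delta u=\sum_kS_k(v)\,(\pi^k-\mu^k)+\sum_k\Delta z_k\,(\eps-\DD)\Gamma^k .
\end{equation}
For $\tau_0>0$, let $a^\flat$ be the function on $\R^N$ defined by $u=U(-\tau_0,\cdot)$ and $z_k=\nu(\tau_0+|x|^2)^{-\lambda}$. For small $\nu$, Lemma \ref{pump} gives
\begin{equation}\label{flat}
0<a_i^\flat\le C(\tau_0+|x|^2)^{-\lambda}.
\end{equation}

\subsection{Blow-up in a bounded domain}

We use the following standard interior estimate \cite{LSU}. Suppose that a solution of an inhomogeneous heat equation is bounded in a cylinder, and that its source has $k$ bounded space derivatives. Then the solution has $k+1$ bounded space derivatives in a smaller cylinder. This holds up to the initial time if the datum is bounded in $C^{k+1}$. The balls $B_r$ below are centred at $0$.

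\begin{lem}\label{blow}
There are $\delta,\nu,\omega>0$ with the following property. Let $f$ be a mass action nonlinearity of order $Q$ whose coefficients of degree $Q$ are within $\omega$ of those of $f^0$. Let the diagonal matrix $\DD'$ be within $\omega$ of $\DD$. Let $\rho$ be small enough, depending on $f$, with $\overline{B_{6\rho}}\subset\Omega$. Let $K>0$, and let $\tau_0$ be small enough, depending on $f,\rho,K$.

If $a_0\in C(\overline\Omega)^n$ is positive, smooth in $B_{6\rho}$, and
\begin{equation}\label{data}
\max_i\,\sup_{\Omega\setminus B_\rho}a_{i0}<K,\qquad\|a_0-a^\flat\|_{C^{12}(B_{6\rho})}<\tau_0,
\end{equation}
then the solution of $\pa_ta-\DD'\Delta a=f(a)$ with \eqref{neu} blows up at a time $T_*<2\tau_0$, at a single point $x_*\in B_\rho$, and satisfies \eqref{rate}.
\end{lem}

\begin{proof}[Proof of Lemma \ref{blow}]
The parameters are chosen in the order $\delta,\nu,\omega,\rho,\tau_0$. Constants $C$ depend on none of them, $C_\delta$ only on $\delta$, and $C_\nu$ only on $\delta,\nu$. Constants $C_*$ may depend on everything except $\tau_0$ and $a_0$.

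We first extend the solution to $\R^N$. Let $\chi$ be a smooth cut-off, equal to $1$ on $B_{3\rho}$ and supported in $B_{4\rho}$. Set
\[
a^e=a^\flat+t\bigl(\DD\Delta a^\flat+f^0(a^\flat)\bigr),\qquad\tilde a=\chi a+(1-\chi)a^e .
\]
In this proof $(v,z)=\tilde a$, $u$ is given by \eqref{udef}, and $w=u_2^{-1/\lambda}$. By Lemma \ref{pump}, we can fix $C_0$ such that $2/C_0\le(-t+|x|^2)^\lambda U_j\le C_0/2$. Let $T_*$ be the lifespan of $a$. We assume that on $[0,t_1]$, with $t_1<\min\{T_*,2\tau_0\}$,
\begin{equation}\label{H}
\begin{gathered}
\mathcal N\le\tfrac12,\qquad C_0^{-1}\le w^\lambda u_j\le C_0,\qquad w^\lambda|z_k|\le\sqrt\nu\qquad\text{on }\R^N,\\
a_i\le K+1\qquad\text{on }\Omega\setminus B_{2\rho},
\end{gathered}
\end{equation}
and we show that each of these bounds improves. They hold strictly at $t=0$. Indeed, for the term $\pa_tw$ this follows from the equation and \eqref{data}, as in the steps below, and for the others it follows from \eqref{data} directly. Note that \eqref{H} gives $v_j\asymp w^{-\lambda}$ for small $\nu$.
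\smallskip

Step 1: Away from the peak. For $|x|\ge\rho$ we have $w\asymp|x|^2$, since $t\le2\tau_0$. Thus $a_i\le C_*$ on $\Omega\setminus B_\rho$. Let $\zeta\ge0$ be smooth, equal to $1$ on $B_\rho$ and supported in $B_{2\rho}$. Comparison in $\Omega\setminus B_\rho$ gives $a_i\le K+C_*\zeta+C_*'t$. Hence $a_i\le K+\frac12$ outside $B_{2\rho}$.

On $B_{5\rho}\setminus B_{2\rho}$, interior estimates bound $a$ in $C^{10}$ and $\pa_ta$ in $C^8$ by $C_*$. On this annulus we therefore have
\begin{equation}\label{annulus}
\|a(t)-a^e(t)\|_{C^8}\le C_*\tau_0 .
\end{equation}

Step 2: The residual. We claim that $R=\pa_t\tilde a-\DD\Delta\tilde a-f^0(\tilde a)$ satisfies
\begin{equation}\label{res}
|\nabla^kR|\le\nu\,w^{-1-\lambda-k/2},\qquad k\le6 .
\end{equation}
We write $R=\chi\bigl[(f-f^0)(a)+(\DD'-\DD)\Delta a\bigr]+R'$. The term $R'$ vanishes on $B_{3\rho}$. By \eqref{annulus}, \eqref{Ubounds} and the definition of $a^e$, it satisfies $|\nabla^kR'|\le C_*\tau_0|x|^{-4-2\lambda-k}$.

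Let $x\in B_{4\rho}$ and $\ell=c\sqrt{w(t,x)}$, with $c$ a small fixed constant. Then $\ell\le\rho$. On the backward parabolic cylinder of radius $\ell$ at $(t,x)$, cut at time $0$, we have $w\asymp\ell^2$ and $|a|\le C\ell^{-2\lambda}$. The function $\ell^{2\lambda}a(t+\ell^2s,x+\ell y)$ solves the same system, except that the terms of degree $j<Q$ are multiplied by $\ell^{2\lambda(Q-j)}$. Their coefficients are then at most $\omega$, if $\rho$ is small. When the cylinder reaches time $0$, the rescaled datum is bounded in $C^{12}$. Interior estimates give $|\nabla^ka|\le C_\nu w^{-\lambda-k/2}$ for $k\le8$.

The derivatives of order $k\le6$ of the first term in $R$ are thus bounded by $C_\nu\,\omega\,w^{-1-\lambda-k/2}$. This proves \eqref{res} for small $\omega$ and $\tau_0$.
\smallskip

Step 3: The intermediates. We show by induction on $k\le6$ that
\begin{equation}\label{fast}
|\nabla^kv|\le C_\delta\,w^{-\lambda-k/2},\qquad|\nabla^kz|\le C_\delta\,\nu\,w^{-\lambda-k/2}.
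\end{equation}
Suppose that the first bound holds up to order $k$ and the second one up to order $k-1$. For $k=0$, this is given by \eqref{H}. The function $\tilde a$ satisfies \eqref{forward} with the extra source $R$. Hence a derivative $Z$ of order $k$ of $z_j$ satisfies
\[
\bigl|\pa_tZ-\eps\Delta Z+\nu^{-1}\Pi_j(v)Z\bigr|\le C_\delta\,w^{-1-\lambda-k/2},
\]
and $|Z|\le C\nu w^{-\lambda-k/2}$ at $t=0$. We have $\Pi_j(v)\ge c/w$, and $w$ is comparable to a weight $W$ as in the proof of Lemma \ref{core}. Lemma \ref{barrier} with $\Lambda=c/\nu$ gives the second bound at order $k$.

Consequently, the derivatives of order $i\le k$ of the source of $v$ are bounded by $C_\delta w^{-1-\lambda-i/2}$, uniformly in $\nu$. The interior estimate, rescaled as in Step 2, gives the first bound at order $k+1$. This proves \eqref{fast}.
\smallskip

Step 4: Conclusion. By \eqref{ueq}, $u$ satisfies the equations in \eqref{red}. The errors $e_j$ are linear combinations, with bounded coefficients, of $S_k(v)-S_k(u)$, $\Delta z_k$ and the components of $R$. By \eqref{res} and \eqref{fast},
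\[
|\nabla^ke_j|\le C_\delta\,\nu\,w^{-1-\lambda-k/2},\qquad k\le4 .
\]
We choose $\nu$ so that $C_\delta\nu\le\min\{\delta^2,\sqrt\nu/2\}$. Condition \eqref{init} follows from \eqref{data} for small $\tau_0$. Lemma \ref{core} applies. For $\delta$ small, it improves the first two bounds in \eqref{H}, and \eqref{fast} improves the third.

The quantities in \eqref{H} are continuous in time for the uniform norm, since $\tilde a=a^e$ outside a compact set. Hence \eqref{H} and \eqref{concl} hold for all $t<\min\{T_*,2\tau_0\}$. As $\tau(t)>0$, estimate \eqref{concl} forces $T_*\le(1+C\delta)\tau_0<2\tau_0$.

The $L^\infty$ norm of $a$ blows up at $T_*$, so $\tau(t)\to0$ by \eqref{H}. By \eqref{xi}, $\tau(t)\asymp T_*-t$, and $\xi(t)$ has a limit $x_*\in B_\rho$ with $|\xi(t)-x_*|\le C\delta\sqrt{\tau(t)}$. Thus $w\asymp T_*-t+|x-x_*|^2$, and the remaining claims follow from \eqref{H}.
\end{proof}

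We fix $\delta,\nu,\omega$ as in Lemma \ref{blow}, and then $\gamma$ so small that the lemma applies to the reversible network \eqref{network}. This is the system of Propositions \ref{main} and \ref{stable}.

\section{Perturbations in $L^p$ and generic blow-up}\label{s5}

Below $p_c$, the usual continuous dependence argument is not available. We replace it by the following lemma, which holds for any detailed balanced system.

\begin{lem}\label{Lp}
Let \eqref{sys} be detailed balanced, and let $\bar a$ be a positive classical solution, continuous and with bounded gradient on $[0,t_0]\times\overline\Omega$. For every $p>1$ and $\eta>0$, there is $\eta'>0$ such that any classical solution $a$ on $]0,t_0]$ with $\|a_0-\bar a(0)\|_{L^p}\le\eta'$ satisfies
\[
|a-\bar a|\le\eta\quad\text{on }[t_0/2,t_0]\times\overline\Omega .
\]
\end{lem}

\begin{proof}[Proof of Lemma \ref{Lp}]
For small $\eta'$, no component of $a_0$ vanishes identically, so $a>0$ for $t>0$ by the strong maximum principle. Let $\mathcal K\subset\,]0,\infty[^n$ be a compact neighbourhood of the range of $\bar a$. Following \cite{Fi17}, we define for $c\in\mathcal K$
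\[
H(a,c)=\sum_i\Bigl(a_i\log\frac{a_i}{a_{i\infty}}-a_i+c_i-\zeta(a)\,a_i\log\frac{c_i}{a_{i\infty}}\Bigr).
\]
Here $\zeta(a)=\zeta_0(L^{-1}\log\sum_ia_i)$, where $\zeta_0$ is smooth, equal to $1$ on $]-\infty,1]$ and to $0$ on $[2,\infty[$. For $\sum a_i\le e^L$, $H$ is the usual relative entropy. The Hessian in $a$ of the term containing $\zeta$ is bounded by $C/(L|a|)$. Put
\[
g=|\sqrt a-\sqrt c|,\qquad Y(a,c)=g^2+g^{2+1/N},
\]
where square roots are taken componentwise. For a fixed large $L$, we have
\begin{gather}
\sum_{i,j}d_i\,\pa_{a_i}\pa_{a_j}H\;\nabla a_i\cdot\nabla a_j\ge C^{-1}|\nabla\sqrt a|^2,\qquad\pa_aH\cdot f(a)\le C,\label{H1}\\
g^2\le CH,\qquad H+\sum_ia_i|\pa_{a_i}H|^2\le CY .\label{H2}
\end{gather}
The second inequality in \eqref{H1} follows from \eqref{ent}, because $\zeta$ has bounded support.
\smallskip

Step 1: Smallness in the mean. Evaluating $H$ at $(a,\bar a)$, we compute
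\begin{align*}
\frac d{dt}\int_\Omega H={}&\int_\Omega\bigl(\pa_aH\cdot f(a)+\pa_cH\cdot f(\bar a)\bigr)\\
&-\int_\Omega\sum_id_i\bigl(\nabla(\pa_{a_i}H)\cdot\nabla a_i+\nabla(\pa_{c_i}H)\cdot\nabla\bar a_i\bigr).
\end{align*}
The first integrand is $O(|a-\bar a|^2)$ near $a=\bar a$, and at most $C(1+|a|)$ everywhere. It is therefore at most $CH$. Where $\sum a_i\le e^L$, the second integrand equals $\sum d_ia_i|\nabla\log(a_i/\bar a_i)|^2\ge0$. Elsewhere it is at least
\[
C^{-1}|\nabla\sqrt a|^2-C|\nabla a|-C|a|\ge-C|a|\ge-CH .
\]
Since $H\le C(|a-\bar a|+|a-\bar a|^p)$, Gronwall's lemma shows that $\sqrt a-\sqrt{\bar a}$ is small in $L^\infty(0,t_0;L^2)$ when $\eta'$ is small.

The decrease of the free energy bounds $\nabla\sqrt a$ in $L^2(]0,t_0[\times\Omega)$. We recall the parabolic Sobolev inequality
\begin{equation}\label{sob}
\iint|\varphi|^{2+4/N}\le C\Bigl(\sup_t\int_\Omega\varphi^2\Bigr)^{2/N}\iint\bigl(|\nabla\varphi|^2+\varphi^2\bigr).
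\end{equation}
It implies that $\int_0^{t_0}\!\int_\Omega Y(a,\bar a)\to0$ as $\eta'\to0$, uniformly in $a$.
\smallskip

Step 2: Local estimates. Fix $(t,x)\in[t_0/2,t_0]\times\overline\Omega$. For $r^2<t_0/2$ and a constant $c\in\mathcal K$, let
\[
\mathcal Q_r=\,]t-r^2,t]\times(B_r(x)\cap\Omega),\qquad\mathcal E=\mathcal E(r,c)=r+r^{-N-2}\iint_{\mathcal Q_r}Y(a,c),
\]
and assume $\mathcal E\le1$. We multiply \eqref{sys} by $\varphi^2\pa_{a_i}H(a,c)$, where $\varphi$ is a standard cut-off for $\mathcal Q_r$, equal to $1$ on $\mathcal Q_{r/2}$. By \eqref{H1}, \eqref{H2} and Young's inequality,
\[
\sup_s\int_\Omega\varphi^2g^2+\iint\varphi^2|\nabla\sqrt a|^2\le Cr^N\mathcal E .
\]
Applying \eqref{sob} to $\varphi g$, we get
\begin{equation}\label{cacc}
\iint_{\mathcal Q_{r/2}}|\nabla\sqrt a|^2\le Cr^N\mathcal E,\qquad\iint_{\mathcal Q_{r/2}}g^{2+4/N}\le Cr^{N+2}\mathcal E^{1+2/N}.
\end{equation}

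Let $\psi\in C_c^\infty(]0,\infty[^n)$ equal $1$ on a neighbourhood $\mathcal V$ of $\mathcal K$, and put $b_i=\psi(a)(a_i-c_i)$. Then
\[
\pa_tb_i-d_i\Delta b_i=\operatorname{div}F_i+J_i,\qquad F_i=\sum_j(d_j-d_i)\,\pa_{a_j}b_i\,\nabla a_j,
\]
with $|J|\le C(1+|\nabla\sqrt a|^2)$. The field $F$ vanishes where $a\in\mathcal V$, and $g$ is bounded below where $a\notin\mathcal V$. Hence $|F|\le Cg|\nabla\sqrt a|$. By \eqref{cacc},
\[
\iint_{\mathcal Q_{r/2}}\bigl(r|F|+r^2|J|\bigr)\le Cr^{N+2}\mathcal E .
\]
Let $b'$ be the weak solution of the same Neumann problems, with $F,J$ replaced by $0$ outside $\mathcal Q_{r/2}$, and with zero datum at time $t-r^2/4$. The Neumann heat semigroup satisfies $\|\nabla e^{s\Delta}\|_{L^\infty\to L^\infty}\le Cs^{-1/2}$ for bounded $s$. By duality, $\iint_{\mathcal Q_{r/2}}|b'|\le Cr^{N+2}\mathcal E$.

The difference $b-b'$ solves homogeneous heat equations in $\mathcal Q_{r/2}$, with the Neumann condition on $\pa\Omega$. The mean of its modulus is at most $C\sqrt{\mathcal E}$, since $|b|\le Cg$. By local H\"older estimates up to the boundary \cite{LSU}, there are a fixed $\sigma>0$ and a vector $h$, $|h|\le C\sqrt{\mathcal E}$, such that
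\begin{equation}\label{holder}
|b-b'-h|\le C\vartheta^\sigma\sqrt{\mathcal E}\quad\text{on }\mathcal Q_{\vartheta r},\qquad0<\vartheta\le\tfrac14 .
\end{equation}

Step 3: Decay of the excess. Let $c'=c+h$, assume $c'\in\mathcal K$, and put $g'=|\sqrt a-\sqrt{c'}|$. Distinguishing the cases $a\in\mathcal V$ and $a\notin\mathcal V$, we see that $g'\le C|b-h|+Cg^2$. By \eqref{holder}, for a suitable $C_1$, the function $g''=(g'-C_1\vartheta^\sigma\sqrt{\mathcal E})_+$ is at most $C(|b'|+g^2)$ on $\mathcal Q_{\vartheta r}$. Also $g''\le g'\le g+C\sqrt{\mathcal E}$. Thus
\[
\iint_{\mathcal Q_{\vartheta r}}g''\le Cr^{N+2}\mathcal E,\qquad\iint_{\mathcal Q_{\vartheta r}}(g')^{2+4/N}\le Cr^{N+2}\mathcal E^{1+2/N}.
\]
We use H\"older's inequality to estimate the integrals of $(g'')^2$ and $(g')^{2+1/N}$, and obtain
\[
\mathcal E(\vartheta r,c')\le(\vartheta+C\vartheta^{2\sigma})\,\mathcal E+C\vartheta^{-N-2}\bigl(\mathcal E^{1+\frac2{N+4}}+\mathcal E^{1+\frac1{2N}}\bigr).
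\]
We fix $\vartheta$ small. The right-hand side is then at most $\mathcal E/2$ whenever $\mathcal E$ is below a fixed threshold.

We start from $c=\bar a(t,x)$. By the uniform continuity of $\bar a$ and Step 1, $\mathcal E_0=\mathcal E(r,c)$ is as small as we wish, uniformly in $(t,x)$, if first $r$ and then $\eta'$ are small. Iterating, we get constants $c^{(k)}$ with
\[
\mathcal E(\vartheta^kr,c^{(k)})\le2^{-k}\mathcal E_0,\qquad|c^{(k)}-\bar a(t,x)|\le C\sqrt{\mathcal E_0}.
\]
In particular they all stay in $\mathcal K$. Since $a$ is continuous, $c^{(k)}\to a(t,x)$. Hence $|a(t,x)-\bar a(t,x)|\le C\sqrt{\mathcal E_0}\le\eta$.
\end{proof}

\begin{proof}[Proof of Propositions \ref{main} and \ref{stable}]
Let $b$ be smooth, positive, and constant near $\pa\Omega$. Such functions are dense in $L^p_+$. We may assume $0\in\Omega$. For small $\rho$, let $\chi$ be a cut-off equal to $1$ on $B_{7\rho}$ and supported in $B_{8\rho}\Subset\Omega$. Put
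\[
\bar a_0=\chi\,a^\flat+(1-\chi)\,b .
\]
By \eqref{flat}, uniformly in $\tau_0$,
\[
\|\bar a_0-b\|_{L^p}\le C\rho^{N/p-2\lambda}+C\|b\|_{L^\infty}\,\rho^{N/p}.
\]
Since $p<p_c=N/(2\lambda)$, we can fix $\rho$ so that this is as small as we wish. By \eqref{flat} again, $\bar a_0$ satisfies \eqref{data} with some $K$ independent of $\tau_0$. We then fix $\tau_0<T/3$ small enough for Lemma \ref{blow}.

The solution $\bar a$ with datum $\bar a_0$ is positive and smooth up to $t=0$. Hence $\bar a(t_0)$ still satisfies \eqref{data} for some $t_0\in\,]0,\tau_0[$. By interior estimates and interpolation, there is $\eta>0$ such that any classical solution with
\begin{equation}\label{close}
|a-\bar a|\le\eta\quad\text{on }[t_0/2,t_0]\times\overline\Omega
\end{equation}
is positive and satisfies \eqref{data} at time $t_0$. By Lemma \ref{blow}, such a solution blows up before time $t_0+2\tau_0<T$, at a single point, with the rate \eqref{rate}.

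By continuous dependence, all data in a neighbourhood of $\bar a_0$ in $C(\overline\Omega)^n$ have a solution on $[0,t_0]$ which satisfies \eqref{close}. The union of these neighbourhoods, over all the data $\bar a_0$ constructed above, is the set required in Proposition \ref{stable}.

Finally, let $\eta'$ be given by Lemma \ref{Lp}, and let $a_0\in L^p_+$ satisfy $\|a_0-\bar a_0\|_{L^p}<\eta'$. A classical solution on $]0,T[$ with datum $a_0$ would satisfy \eqref{close}, and would therefore blow up before time $T$. So there is no such solution. The union $\mathcal G_T$ of these open balls is dense in $L^p_+$, because their centres are. This proves the first statement of Proposition \ref{main}. The other two follow from the blow-up alternative and from Baire's theorem.
\end{proof}

\end{document}
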